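# Non-vanishing of Rankin–Selberg $L$-values in cyclotomic towers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a number field, and let $\pi,\pi'$ be cuspidal, cohomological automorphic representations of $\mathrm{GL}_n(\mathbf A_F)$ and $\mathrm{GL}_{n'}(\mathbf A_F)$. Under an ordinarity condition at $p$, we show that the ratios of consecutive critical values of the cyclotomic twists of $L(s,\pi\times\pi'^\vee)$ are interpolated by a non-zero $p$-adic meromorphic function. We deduce that if the centre is critical, and is not the only critical point, then only finitely many of these twists vanish there. No self-duality is assumed, and $F$, $n$ and $n'$ are arbitrary.

**Contents**

1. Introduction
2. Eisenstein cohomology
3. Ordinary vectors in induced representations
4. Ordinary cohomology in a cyclotomic family
5. Proofs of the main results

## 1. Introduction

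### 1.1. Context

Let $F$ be a number field, and let $\pi,\pi'$ be unitary cuspidal automorphic representations of $\mathrm{GL}_n(\mathbf A_F)$ and $\mathrm{GL}_{n'}(\mathbf A_F)$. We write $L(s,\pi\times\pi'^\vee)$ for the finite part of the Rankin–Selberg $L$-function. A Dirichlet character $\chi$ defines a Hecke character of $F$, and hence a twist $\pi\chi$. Rohrlich's theorem on modular forms is expected to generalise as follows.

**1.1.1. Conjecture.** *Let $p$ be a prime. Then $L(\frac12,\pi\chi\times\pi'^\vee)\ne0$ for all but finitely many Dirichlet characters $\chi$ of $p$-power conductor.*

The closest results known to us are these:

- Rohrlich proved the conjecture for holomorphic newforms [Roh84, Roh88].
- For standard $L$-functions, analytic methods give infinitely many non-vanishing twists, of unrestricted conductor, for $\mathrm{GL}_2$ over any number field [Roh89], and for $\mathrm{GL}_3$ and $\mathrm{GL}_4$ over $\mathbf Q$ [Luo05, RY23].
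- When a bounded $p$-adic $L$-function is available, non-vanishing at a non-central critical point can be transported to the centre. Dimitrov–Januszewski–Raghuram [DJR20] did this for ordinary representations of $\mathrm{GL}_{2m}$ over totally real fields which have a Shalika model. Januszewski [Jan24] did it for nearly ordinary representations of $\mathrm{GL}_{m+1}\times\mathrm{GL}_m$ with interlacing weights.

The last approach needs an integral representation of the $L$-function with a cohomological interpretation. For general $(n,n')$ none is known, and the $p$-adic $L$-function predicted by Coates and Perrin-Riou [CP89] is not available. However, Harder and Raghuram [HR20, Rag22] have shown that the *ratio* of two consecutive critical values can be read off from the Eisenstein cohomology of $\mathrm{GL}_{n+n'}$. We interpolate these ratios $p$-adically, and show that this is enough for non-vanishing.

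### 1.2. Results of this paper

Fix a prime $p$ and an isomorphism $\overline{\mathbf Q}_p\cong\mathbf C$, by which we identify the two fields. Normalise the valuation by $\operatorname{val}(p)=1$. We write $\tau\mid v$ if the embedding $\tau:F\to\mathbf C$ induces the $p$-adic place $v$.

We call $\pi$ *cohomological* if $\pi|\det|^x$ is regular algebraic for some $x\in\frac12\mathbf Z$. Suppose that $\pi$ and $\pi'$ are cohomological. Let $a_{\tau,1}>\dots>a_{\tau,n}$ and $b_{\tau,1}>\dots>b_{\tau,n'}$ be their infinitesimal characters at $\tau$, and put
$$\mathbf a_\tau=(a_{\tau,1},\dots,a_{\tau,n},b_{\tau,1},\dots,b_{\tau,n'}),\qquad h=\min_{\tau,i,k}|a_{\tau,i}-b_{\tau,k}|\in\tfrac12\mathbf Z .$$
By Clozel's purity lemma [Clo90], $\pi_\infty$ and $\pi'_\infty$ are tempered. If $h>0$, the archimedean $L$-factor is a product of terms $\Gamma_{\mathbf C}(s+|a_{\tau,i}-b_{\tau,k}|)$, and the critical points are $1-h,2-h,\dots,h$.

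Let $G=\mathrm{GL}_{n+n'}$ and $M=\mathrm{GL}_n\times\mathrm{GL}_{n'}$.

**1.2.1. Definition.** The pair $(\pi,\pi')$ is *ordinary at $p$* if for each $v\mid p$ there is a cocharacter $\eta_v\in\mathbf Z^{n+n'}$ of the diagonal torus with the following properties.

1. The centraliser $C_v$ of $\eta_v$ in $G$ is contained in $M$.
2. For each $\tau\mid v$, if $\eta_{v,i}>\eta_{v,k}$ then $\mathbf a_{\tau,i}>\mathbf a_{\tau,k}$.
3. Let $Q_v=C_vN_v$ be the parabolic subgroup such that the roots of $N_v$ are positive on $\eta_v$, and let $t_v=\eta_v(p)$. In the normalised Jacquet module of $\pi_v\otimes\pi'_v$ along $Q_v\cap M$, let $\theta_v$ be the summand on which the eigenvalues of $t_v$ have valuation $-\sum_{\tau\mid v}\langle\mathbf a_\tau,\eta_v\rangle$. Then $\theta_v$ is irreducible (in particular, non-zero).

We then put $d_v=\#\{(i,k):a_{\tau,i}>b_{\tau,k}\}$, which is independent of $\tau\mid v$.

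**1.2.2. Example.** The condition at $v$ holds in each of the following situations, provided that $h>0$.

(a) Suppose that $\pi$ and $\pi'$ are ordinary at $v$ in the sense of Hida, and that the entries of $\mathbf a_\tau$ are in the same relative order for all $\tau\mid v$. (The second assumption is vacuous if $F_v=\mathbf Q_p$.) Ordinarity means that the Jacquet module along the upper triangular Borel subgroup of $M$ contains a character whose $i$th component has valuation $-\sum_{\tau\mid v}\mathbf a_{\tau,i}$ at $p$. Take $\eta_v$ regular, ordered like $\mathbf a_\tau$. The other constituents are non-trivial permutations of this character, and their values at $t_v$ have strictly larger valuation.

(b) Suppose that $a_{\tau,n}>b_{\tau,1}$ for all $\tau\mid v$, or that $a_{\tau,1}<b_{\tau,n'}$ for all $\tau\mid v$. We can then take $C_v=M$ and $\theta_v=\pi_v\otimes\pi'_v$. The valuation is correct because the $p$-adic avatar of an algebraic Hecke character takes unit values. In this case nothing is assumed about $\pi_v$ and $\pi'_v$.

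Let $\Gamma=1+2p\mathbf Z_p$, and write $x=\omega(x)\langle x\rangle$ for $x\in\mathbf Z_p^\times$, with $\langle x\rangle\in\Gamma$ and $\omega(x)$ a root of unity. Define
$$\epsilon:F^\times\backslash\mathbf A_F^\times\to\mathbf Z_p^\times,\qquad \epsilon(x)=\operatorname{sgn}(\operatorname{Nm}x_\infty)\,|x^\infty|\operatorname{Nm}(x_p).$$
We regard characters of $\Gamma$ as characters of $\mathbf Z_p^\times$, and finite order characters of $\mathbf Z_p^\times$ as Hecke characters by composition with $\epsilon$. Let $\Lambda_{\mathbf C}=\mathbf Z_p[[\Gamma]]\otimes_{\mathbf Z_p}\mathbf C$. This is a domain of functions on the $p$-adic characters of $\Gamma$, and each non-zero element has only finitely many zeros. Let $s_0\in\{0,\frac12\}$ be congruent to $h$ modulo $\mathbf Z$.

**1.2.3. Theorem.** *Let $\pi,\pi'$ be cohomological, with $h\ge1$, and suppose that $(\pi,\pi')$ is ordinary at $p$. Then there are a non-zero element $\mathcal R\in\operatorname{Frac}\Lambda_{\mathbf C}$ and constants $\Omega_j\in\mathbf C^\times$ with the following property. For each integer $j\geq 0$ with $s_0+j\le h-1$, and all but finitely many finite order characters $\chi$ of $\Gamma$,*
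$$\mathcal R(x^j\chi)=\Omega_j\prod_{v\mid p}q_v^{-d_vc(\chi_v)}\cdot\frac{L(s_0+j,\ \pi\chi\omega^{-j}\times\pi'^\vee)}{L(s_0+j+1,\ \pi\chi\omega^{-j}\times\pi'^\vee)}.$$

Here $q_v$ is the size of the residue field and $c(\chi_v)$ is the conductor exponent. The assertion that $\mathcal R\neq0$ gives the following case of Conjecture 1.1.1.

**1.2.4. Theorem.** *Let $\pi,\pi'$ be cohomological, with $h\in\{\frac32,\frac52,\dots\}$, and suppose that $(\pi,\pi')$ is ordinary at $p$. Then $L(\frac12,\pi\chi\times\pi'^\vee)\ne0$ for all but finitely many Dirichlet characters $\chi$ of $p$-power conductor.*

Over a CM field, both hypotheses can be arranged by a twist.

**1.2.5. Corollary.** *Suppose that $F$ contains a totally imaginary CM field $F_0$, and let $\pi,\pi'$ be any cohomological cuspidal representations. Then there is a unitary Hecke character $\xi$, algebraic up to a half-integral power of the norm, such that $\frac12$ is critical for $L(s,\pi\xi\times\pi'^\vee)$ and the following holds. For every prime $p$ which splits completely in $F_0$, we have*
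$$L(\tfrac12,\pi\xi\chi\times\pi'^\vee)\neq0$$
*for all but finitely many Dirichlet characters $\chi$ of $p$-power conductor.*

The proofs have two ingredients.

**1.2.6.** Let $P_+$ and $P_-$ be the two parabolic subgroups of $G$ with Levi subgroup $M$. If $s$ and $s+1$ are critical, a twist of $\pi\chi|\det|^s\otimes\pi'$ contributes to the cohomology of both of the corresponding boundary faces. For $s\ge0$, the classes which extend to the whole locally symmetric space form the graph of a map from the $P_+$-part to the $P_-$-part, and this map is a multiple of $L(s)/L(s+1)$. For $s\le0$, every class in the $P_-$-part extends, whatever the $L$-values are.

**1.2.7.** We place all of these spaces in a single family over the Iwasawa algebra. On each face the twisting character extends to a character of $P_\pm$, so the target of the restriction map is a constant family. Surjectivity onto the $P_-$-part at one point with $s\le 0$ therefore implies surjectivity at almost every point. At $s=\frac12$, this forces the central value to be non-zero. The argument involves no residual Galois representation and no computation of archimedean integrals.

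### 1.3. Remarks

As an example, let $\Delta$ and $g$ be the level one newforms of weights $12$ and $16$. Their symmetric powers are cuspidal automorphic [NT21]. For every odd $m$, the pair $(\operatorname{Sym}^2\Delta,\operatorname{Sym}^mg)$ has $h=\frac72$, so Theorem 1.2.4 applies at any prime where both forms are ordinary.

We do not prove Conjecture 1.1.1 in full. The method needs ordinarity, and it says nothing when the centre is the only critical point. We do not determine the constants $\Omega_j$. One expects $\mathcal R$ to be, up to a constant, the quotient of a $p$-adic $L$-function by its cyclotomic shift, but we do not construct that $L$-function.

The argument of §2 is that of Harder and Raghuram. The $p$-adic variation of ordinary Eisenstein cohomology was considered by Harder [Har11]. The idea of using a neighbouring critical point to prove non-vanishing is taken from [DJR20, Jan24].

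### 1.4. Notation

From now on $(\pi,\pi')$ satisfies the hypotheses of Theorem 1.2.3. "Almost all" means "all but finitely many".

Let $P_+=MU_+$ and $P_-=MU_-$ be the block upper and lower triangular parabolic subgroups, with modulus characters $\delta_\pm$. Let $\nu:P_\pm\to\mathbf G_m$ be the determinant of the $\mathrm{GL}_n$-block. Induction and Jacquet modules are normalised unless we say otherwise, and $I_\pm=\operatorname{Ind}_{P_\pm}^G$. At finite places, the measure on each root subgroup gives volume $1$ to $\mathcal O_v$.

Choose $c_0\in\frac12\mathbf Z$ with $b_{\tau,k}+c_0\in\frac{n+n'-1}2+\mathbf Z$, and put
$$\sigma=(\pi|\det|^{s_0}\otimes\pi')\otimes|\det|^{c_0}.$$
A *classical point* is a character $\kappa=x^j\chi$ of $\Gamma$, where $\chi$ has finite order, $j\in\mathbf Z$, and $s:=s_0+j$ satisfies $|s|\le h-1$. We attach to it the Hecke character $\psi_\kappa=|\cdot|^j\chi\omega^{-j}$. For a finite idele $x$,
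$$\kappa(\langle\epsilon(x)\rangle)=\psi_\kappa(x)\operatorname{Nm}(x_p)^j.\tag{1.4.1}$$
Put $\sigma_\kappa=\sigma\otimes(\psi_\kappa\circ\nu)$. We realise it on the space of $\sigma$, multiplying automorphic forms by $\psi_\kappa\circ\nu$. Its archimedean component depends only on $j$.

The infinitesimal character of $I_\pm(\sigma_\kappa)$ at $\tau$ is
$$\mathbf a_\tau(j)=(a_{\tau,i}+s+c_0;\ b_{\tau,k}+c_0).$$
Since $|s|<h$, its entries are distinct and are in the same relative order as those of $\mathbf a_\tau$. Let $V_j$ be the irreducible algebraic representation of $\operatorname{Res}_{F/\mathbf Q}G$ whose dual has this infinitesimal character.

Fix a non-empty finite set $S$ of finite places prime to $p$, containing all such places at which $\pi$ or $\pi'$ ramifies. Let $K^p=\prod_{v\nmid p\infty}K_v$, where $K_v=G(\mathcal O_v)$ for $v\notin S$ and $K_v$ is a principal congruence subgroup for $v\in S$. We take the latter small enough that $K^pG(\mathcal O_F\otimes\mathbf Z_p)$ is neat and $I_\pm(\sigma^{p,\infty})^{K^p}\ne0$. Let $\mathcal K=\prod_{v\in S}G(\mathcal O_v)$. Restriction of functions to $\mathcal K$ identifies $I_\pm(\sigma_\kappa^{p,\infty})^{K^p}$ with a non-zero finite-dimensional space $Y_\pm$ which does not depend on $\kappa$.

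## 2. Eisenstein cohomology

In this section we determine which boundary classes attached to $\sigma_\kappa$ extend to the locally symmetric space of $G$. For totally real and totally imaginary fields, and in the extreme degrees, this is done in [HR20, Rag22]. We need arbitrary $F$ and all degrees, so we include the proof.

### 2.1. Intertwining operators

We use the following standard facts about local intertwining operators.

**(J1)** At a finite place, they are rational functions of the unramified twist of the inducing representation, and are generically invertible [Wal03, §IV].

**(J2)** Let $\rho,\rho'$ be irreducible smooth representations of $\mathrm{GL}_a(F_v)$ and $\mathrm{GL}_b(F_v)$, and let $\psi$ be a sufficiently ramified character. Then $L(s,\rho\psi\times\rho'^\vee)=1$. The two operators between the inductions of $\rho\psi\otimes\rho'$ from opposite parabolic subgroups are regular, and their composite is $q_v^{-ab\,c(\psi)}$.

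By multiplicativity, (J2) reduces to the supercuspidal case. There, regularity holds because the two factors are inertially inequivalent [Wal03, §IV.1]. The scalar is given by Shahidi's formula [Sha84] and the stability of local factors [JS85].

**(J3)** At archimedean places, the operators for tempered data, normalised by the usual ratio of local factors, are holomorphic on the closed positive chamber [Art89, Theorem 2.1].

For a classical point $\kappa$ with $s\ge0$, put
$$\mathcal L(\kappa)=\frac{L(s,\pi\chi\omega^{-j}\times\pi'^\vee)}{L(s+1,\pi\chi\omega^{-j}\times\pi'^\vee)}.$$
Since $h>0$, the representation $\pi\chi\omega^{-j}$ is not a twist of $\pi'$ by a power of the norm. The $L$-function is therefore entire [MW89, Appendice], and it has no zeros in $\operatorname{Re}s\ge1$ [JS81, Sha81]. Thus $\mathcal L(\kappa)$ is finite.

By the Gindikin–Karpelevich formula, the global intertwining operator $I_+(\sigma_\kappa)\to I_-(\sigma_\kappa)$ is given on $K^p$-fixed vectors, for almost all such $\kappa$, by
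$$\mathcal L(\kappa)\cdot J_\infty\otimes J_S(\kappa)\otimes J_p.\tag{2.1.1}$$
Here $J_\infty$ and $J_p$ are the unnormalised operators, the global measure constant being placed at infinity. The Euler factors at $S$ have been absorbed into $J_S(\kappa):Y_+\to Y_-$. By (J1), $J_S(\kappa)$ is a tensor product over $v\in S$ of non-zero matrices of rational functions of
$$\psi_\kappa(\varpi_v)=\kappa(\langle q_v\rangle)^{-1}.$$

**2.1.2. Lemma.** *For almost all classical points $\kappa$, the following hold. If $s\ge0$, the Eisenstein series attached to $I_+(\sigma_\kappa)$ and to $I_-(\sigma_\kappa^\vee)$ are holomorphic at these data. If $s\le0$, the same is true for $I_-(\sigma_\kappa)$.*

*Proof.* A cuspidal Eisenstein series is holomorphic wherever its constant terms are [MW95, Ch. IV]. In the first case we must therefore check each factor of (2.1.1). The factor $\mathcal L(\kappa)$ was treated above. Each $\kappa(\langle q_v\rangle)$ takes any given value only finitely often, so $J_S(\kappa)$ is regular for almost all $\kappa$. The same holds for $J_p$, by (J2). The operator $J_\infty$ is regular by (J3), because the archimedean $L$-factor has no pole in $s\ge0$. The other two cases are symmetrical. ∎

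### 2.2. The boundary

Let $D=G(F_\infty)/K_\infty^\circ\mathbf R_{>0}$, where $K_\infty^\circ$ is the identity component of the standard maximal compact subgroup. For a parabolic subgroup $H$ of $G$ (possibly $G$ itself) and an algebraic representation $V$ of $G$, put
$$X_K^H=H(F)\backslash\big(D\times H(\mathbf A_F^\infty)/K\big),\qquad\mathcal H^H(V)=\varinjlim_KH^*(X_K^H,V).$$
Pull-back gives a map $\operatorname{res}:\mathcal H^G(V)\to\mathcal H^H(V)$.

We recall the following description from [Sch83] and [HR20, Ch. 4]. The cohomology of the Borel–Serre face of $X_K^G$ attached to $H$ is the space of $K$-invariants in the unnormalised induction of $\mathcal H^H(V)$. Restriction to the face sends a class $z$ to $g\mapsto\operatorname{res}(gz)$. Moreover, $\mathcal H^H(V)$ is the cohomology of the locally symmetric space of the Levi quotient of $H$, with coefficients in the Lie algebra cohomology $H^*(\mathfrak u_H,V)$.

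By Franke's theorem [Fra98, FS98], the latter is computed by automorphic forms and decomposes according to cuspidal support. For products of general linear groups, the cuspidal support is determined by almost all of the unramified components [JS81, II, Theorem 4.4]. It follows that there is a $P_\pm(\mathbf A_F^\infty)$-equivariant projection onto a direct summand
$$\operatorname{pr}_\pm:\mathcal H^{P_\pm}(V_j)\to W_{\pm,j}\otimes\delta_\pm^{1/2}\sigma_\kappa^\infty,$$
whose kernel has no subquotient that agrees with $\delta_\pm^{1/2}\sigma_\kappa$ at almost all places. Here
$$W_{\pm,j}=H^*\big(\mathfrak m,(K_\infty^\circ\cap M)\mathbf R_{>0}^2;\ \delta_\pm^{1/2}\sigma_{\kappa,\infty}\otimes H^*(\mathfrak u_\pm,V_j)\big)$$
depends only on $j$. We define
$$r_\pm:\mathcal H^G(V_j)\to B_\pm:=W_{\pm,j}\otimes I_\pm(\sigma_\kappa^\infty),\qquad r_\pm(z)(g)=\operatorname{pr}_\pm(\operatorname{res}(gz)).$$

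**2.2.1. Lemma.**

1. *The spaces $W_{\pm,j}$ are non-zero.*
2. *Let $K=K^pK_p$, with $K_p\subset G(\mathcal O_F\otimes\mathbf Z_p)$ open, and let $\mathfrak p$ be the system of unramified Hecke eigenvalues of $I_\pm(\sigma_\kappa)$. Restriction to the faces, followed by $\operatorname{pr}_\pm$, gives an isomorphism $H^*(\partial X_K^G,V_j)_{\mathfrak p}\cong B_+^K\oplus B_-^K$.*

*Proof.* (1) By Kostant's theorem, exactly one constituent of $H^*(\mathfrak u_\pm,V_j)$ has infinitesimal character dual to that of $\delta_\pm^{1/2}\sigma_\kappa$. This cuspidal representation is regular algebraic. By [Clo90, Lemme 3.14], it has non-zero cohomology relative to the identity component of $K_\infty^\circ\cap M$.

It remains to take invariants under the component group, which is non-trivial only at real places. If $F$ has a real place, then $n$ and $n'$ are not both odd, since otherwise both infinitesimal characters would contain $0$ there and $h$ would be $0$. The factor of even rank is isomorphic, at each real place, to its twist by the sign character. Its cohomology therefore contains both characters of $\mathrm O/\mathrm{SO}$, and the invariants are non-zero.

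(2) Suppose that $\mathfrak p$ occurs on the face attached to a proper parabolic subgroup $H$. By the results just recalled, the cuspidal support of the corresponding representation of the Levi quotient consists of the two factors of $\sigma_\kappa$. So $H$ is maximal, and the cuspidal datum is conjugate to $(P_+,\sigma_\kappa)$ or to $(P_-,\sigma_\kappa)$. These two pairs are not conjugate, because the two factors of $\sigma_\kappa$ are not isomorphic. The claim now follows from the Mayer–Vietoris spectral sequence for the covering of the boundary by the closures of its maximal faces. ∎

### 2.3. The image of global cohomology

**2.3.1. Proposition.** *There are linear maps $J_j:W_{+,j}\to W_{-,j}$, defined for $s_0+j\ge0$, such that the following hold for almost all classical points $\kappa$.*

1. *If $s\ge0$, the image of $\mathcal H^G(V_j)^{K^p}$ under $(r_+,r_-)$ is the graph of*
$$\mathcal L(\kappa)\cdot J_j\otimes J_S(\kappa)\otimes J_p:B_+^{K^p}\to B_-^{K^p}.$$
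2. *If $s\le0$, then $r_-:\mathcal H^G(V_j)^{K^p}\to B_-^{K^p}$ is surjective.*

*Proof.* Let $\widetilde W_\pm=H^*(\mathfrak g,K_\infty^\circ\mathbf R_{>0};I_\pm(\sigma_{\kappa,\infty})\otimes V_j)$. By [BW00, III.3.3], this is the tensor product of $W_{\pm,j}$ with an exterior algebra on one generator. Regard the elements of $I_\pm(\sigma_\kappa)$ as functions on $U_\pm(\mathbf A_F)M(F)\backslash G(\mathbf A_F)$. The resulting map from $\widetilde W_\pm\otimes I_\pm(\sigma_\kappa^\infty)$ to the cohomology of the face is the map onto $B_\pm$ given by the projection $\widetilde W_\pm\to W_{\pm,j}$.

For $s\geq 0$, fix a section of this projection and let $J_j$ be the composite
$$W_{+,j}\to\widetilde W_+\xrightarrow{J_\infty}\widetilde W_-\to W_{-,j}.$$
By Lemma 2.1.2, Eisenstein series then give a map $B_+\to\mathcal H^G(V_j)$. The restriction of an Eisenstein class to a face is represented by its constant term [Sch83]. By Langlands' formula for the constant term and (2.1.1), the image of $(r_+,r_-)$ contains the graph in (1). The same construction, starting from $P_-$, proves (2).

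To finish the proof of (1), fix $K=K^pK_p$. Let $R$ be the image of $H^*(X_K^G,V_j)_{\mathfrak p}$ in the boundary cohomology, and let $R'$ be the analogous image for $V_j^\vee$ and $\sigma_\kappa^\vee$. By Stokes' theorem, $R$ and $R'$ annihilate each other under Poincaré duality on the boundary. Lemma 2.2.1 gives
$$\dim R+\dim R'\le\dim B_+^K+\dim B_-^K.$$
The Eisenstein series attached to $I_-(\sigma_\kappa^\vee)$ are holomorphic, so $R'$ surjects onto the analogue of $B_-^K$ for $\sigma_\kappa^\vee$. This analogue has the same dimension as $B_-^K$, by the isomorphism $I_-(\sigma_\kappa^\vee)\cong I_-(\sigma_\kappa)^\vee$ and Poincaré duality for relative Lie algebra cohomology. Hence $\dim R\le\dim B_+^K$, and $R$ equals the graph. ∎

## 3. Ordinary vectors in induced representations

This section computes the operator $J_p$ on ordinary vectors. The answer is the factor at $p$ in Theorem 1.2.3.

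### 3.1. Setup

Let $C=\prod_{v\mid p}C_v(F_v)$, and define $N$, $Q=CN$ and the opposite groups $\overline N,\overline Q$ similarly. In this section, $G$, $M$, $P_\pm$ and $U_\pm$ stand for their points over $F\otimes\mathbf Q_p$. Let $N_0\subset N$ be the subgroup of integral points, and write $C(p^r)$, $\overline N(p^r)$ for principal congruence subgroups.

We have
$$P_\pm\cap\overline QN=(P_\pm\cap\overline Q)(P_\pm\cap N).\tag{3.1.1}$$
Indeed, $P_\pm$ consists of the elements which have a limit under conjugation by a suitable cocharacter of the diagonal torus. The open set $\overline QN\cong\overline Q\times N$ is defined by the non-vanishing of certain principal minors, and these are invariant under this conjugation. So if $\bar qu\in P_\pm$, with $\bar q\in\overline Q$ and $u\in N$, then its limit lies in $\overline QN$. Both $\bar q$ and $u$ therefore have limits.

Let $\theta=\bigotimes_{v\mid p}\theta_v$. Fix $C_0=C(p^{r_0})$, with $r_0\geq1$, such that $Z=\theta^{C_0}$ is non-zero. For $r\ge r_0$, put
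$$K_r=N_0\,C_0\,\overline N(p^r).$$
This is a compact open subgroup, with a natural homomorphism to $C_0/C(p^r)$. By (3.1.1), the groups $K_r\cap P_\pm$ inherit its Iwahori decomposition. Given $\kappa$, we take $r$ large enough that $\psi_\kappa\circ\nu$ factors through $C_0/C(p^r)$, and regard it as a character of $K_r$.

Let $t=\prod_{v\mid p}t_v$, and let $V_j^\circ$ be the eigenspace of $t$ on $V_j$ for the eigenvalue of least valuation. Let $\varrho_\tau$ be the half-sum of the positive roots for the order which makes $\mathbf a_\tau$ dominant. By Definition 1.2.1(2), the roots of $N_v$ are positive for this order when $\tau\mid v$. Hence $V_j^\circ$ is the space of $N$-coinvariants of $V_j$. It is the irreducible representation of $C$ of lowest weight $(\varrho_\tau-\mathbf a_\tau(j))_\tau$. We fix isomorphisms
$$V_j^\circ\cong V_0^\circ\otimes(\operatorname{Nm}\circ\nu)^{-j}.\tag{3.1.2}$$
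The element $t_v$ acts on $V_j^\circ$ by a scalar $m_{v,j}$, and
$$\operatorname{val}\big(m_{v,j}^{-1}\delta_Q(t_v)^{-1/2}\big)=\sum_{\tau\mid v}\langle\mathbf a_\tau(j),\eta_v\rangle.\tag{3.1.3}$$

Let $H\in\{G,P_+,P_-\}$, and let $\Pi$ be an admissible representation of $H$. On the subspace of $\Pi$ where $K_r\cap H$ acts by $\psi_\kappa\circ\nu$, there are commuting operators
$$\mathcal U_v=m_{v,j}^{-1}\sum_u ut_v,\qquad u\in(N_0\cap H)/t_v(N_0\cap H)t_v^{-1}.$$
We write $\Pi^{\kappa\text{-ord}}$ for the summand on which the eigenvalues of every $\mathcal U_v$ are $p$-adic units.

We shall use Casselman's canonical lifting [Cas, §4.1]: for an admissible representation of a reductive group, the summand on which such operators are invertible maps isomorphically onto the corresponding $C_0$-isotypic part of the Jacquet module.

### 3.2. The computation

**3.2.1. Lemma.** *For every classical point $\kappa$, projection to the Jacquet module identifies $(\delta_\pm^{1/2}\sigma_{\kappa,p})^{\kappa\text{-ord}}$ with $Z$. The vector $v_x\in\sigma_p$ corresponding to $x\in Z$ is independent of $\kappa$ and of the sign.*

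*Proof.* The group $U_\pm$ acts trivially. Summation over $N_0\cap U_\pm$ therefore contributes an index, and the product of this index with $\delta_\pm^{1/2}(t_v)$ is $(\delta_{Q\cap M}/\delta_Q)^{1/2}(t_v)$. This does not depend on the sign. It follows that $\mathcal U_v$ induces $m_{v,j}^{-1}\delta_Q(t_v)^{-1/2}t_v$ on the normalised Jacquet module of $\sigma_{\kappa,p}$. By (3.1.3), the unit eigenvalues cut out exactly the twist $\theta_\kappa$ of $\theta$ which occurs in this module. The first claim follows from the canonical lifting.

The isotypic subspace of $\sigma_p$ does not depend on $\kappa$. Neither does $\mathcal U_v$, by (1.4.1), (3.1.2) and the equality $\epsilon(\nu(t_v))=1$. ∎

**3.2.2. Proposition.** *For almost all classical points $\kappa$, there are isomorphisms*
$$Z\to I_\pm(\sigma_{\kappa,p})^{\kappa\text{-ord}},\qquad x\mapsto f_\pm^x,$$
*such that $f_\pm^x(1)=v_x$ and*
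$$J_pf_+^x=\mathcal E(\kappa)f_-^x,\qquad\text{where }\ \mathcal E(\kappa)=\prod_{v\mid p}q_v^{-d_vc(\chi_v)}.$$

*Proof.* Let $\phi^x\in\operatorname{Ind}_{\overline Q}^G\theta_\kappa$ be the function supported on $\overline QN_0=\overline QK_r$ which takes the value $x$ on $N_0$. It transforms under $K_r$ by $\psi_\kappa\circ\nu$. In the sum defining $(\mathcal U_v\phi^x)(g)$, one term survives if $g\in N_0$, and none survives if $g\notin\overline QN_0$. So $\phi^x$ is an eigenvector of $\mathcal U_v$, with eigenvalue $m_{v,j}^{-1}\delta_Q(t_v)^{-1/2}\theta_\kappa(t_v)$. This is a unit.

Define $\phi_M^x\in\operatorname{Ind}_{\overline Q\cap M}^M\theta_\kappa$ in the same way. By second adjointness, the inclusion of $\theta_\kappa$ in the Jacquet module gives a map
$$\varphi:\operatorname{Ind}_{\overline Q\cap M}^M\theta_\kappa\to\sigma_{\kappa,p},$$
which we scale so that $\varphi(\phi_M^x)$ has image $x$ in the Jacquet module. As $\varphi(\phi_M^x)$ is an eigenvector with non-zero eigenvalues, it equals $v_x$.

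Let $Q_\pm=(\overline Q\cap M)U_\pm$, a parabolic subgroup with Levi subgroup $C$. The operator $J_{Q_\pm|\overline Q}$ is a product of operators, each of which moves a block of $C$ in $\mathrm{GL}_n$ past a block in $\mathrm{GL}_{n'}$. By (J2), it is regular at $\theta_\kappa$ for almost all $\kappa$. Put
$$f_\pm^x=I_\pm(\varphi)\big(J_{Q_\pm|\overline Q}\,\phi^x\big).$$
This lies in $I_\pm(\sigma_{\kappa,p})^{\kappa\text{-ord}}$, by equivariance.

For $m\in M$, we have
$$(J_{Q_\pm|\overline Q}\,\phi^x)(m)=\int_{(U_\pm\cap\overline N)\backslash U_\pm}\phi^x(um)\,du.$$
By (3.1.1), the integrand vanishes unless $m\in(\overline Q\cap M)(N_0\cap M)$. For $m\in N_0\cap M$, it is $x$ times the characteristic function of the image of $U_\pm\cap N_0$. This is true for every unramified twist of $\theta_\kappa$, so the calculation is valid after analytic continuation. Under induction in stages, the value of $J_{Q_\pm|\overline Q}\phi^x$ at $1$ is therefore $\phi_M^x$. Hence $f_\pm^x(1)=v_x$, and in particular $x\mapsto f^x_\pm$ is injective.

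Next, $J_p$ is induced by $J_{Q_-|Q_+}$. In the composite $J_{Q_-|Q_+}J_{Q_+|\overline Q}$, the pairs of blocks which are exchanged twice are those whose root spaces make up $U_+\cap N_v$. This group has dimension $d_v$. Multiplicativity [Wal03, §IV.3] and (J2) give
$$J_{Q_-|Q_+}J_{Q_+|\overline Q}=\mathcal E(\kappa)J_{Q_-|\overline Q},$$
which proves the formula for $J_pf_+^x$.

It remains to show that the ordinary part has dimension at most $\dim Z$. By the geometric lemma [BZ77], the Jacquet module of $I_\pm(\sigma_{\kappa,p})$ along $Q$ has a filtration in which one graded piece is the Jacquet module of $\sigma_{\kappa,p}$ along $Q\cap M$. In any irreducible subquotient of another piece, some block of some $C_v$ lying in $\mathrm{GL}_{n'}$ has a cuspidal constituent which comes from $\pi_v\psi_{\kappa,v}$. The character $\nu$ is trivial on this block. Representations with vectors fixed by a given compact open subgroup lie in finitely many Bernstein components, so for almost all $\kappa$ these pieces contain no vector on which $C_0$ acts by $\psi_\kappa\circ\nu$.

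On the remaining piece, $\mathcal U_v$ acts as in the proof of Lemma 3.2.1, and the unit eigenvalues cut out $Z$. The bound follows from the canonical lifting. ∎

## 4. Ordinary cohomology in a cyclotomic family

We now construct maps over the Iwasawa algebra which specialise to $r_+$ and $r_-$. Restriction from $G$ to $P_\pm$ need not commute with the operators $\mathcal U_v$. We get around this by following it with the ordinary projector of the group $P_\pm$ itself.

### 4.1. Reminder on Hida theory

The results of this subsection are due to Hida [Hid95]; see [CN23, §2.2] for a recent account in the parabolic case. We recall the proofs, since we apply them to $P_\pm$ as well as to $G$.

Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbf Q_p$ which contains every conjugate of $F$. Let $\mathcal V_j\subset V_j$ be the dual Weyl module over $\mathcal O$. It is the sum of its weight spaces, so it has a direct summand $\mathcal V_j^\circ=\mathcal V_j\cap V_j^\circ$. We may assume that (3.1.2) is defined over $\mathcal O[1/p]$.

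For $H\in\{G,P_+,P_-\}$, let $X_r^H$ be the space $X^H$ of level $K^pK_r\cap H(\mathbf A_F^\infty)$. A $K_r$-module $A$ defines a local system on $X_r^H$, whose sections satisfy $f(gk)=k_p^{-1}f(g)$. We use two kinds of coefficients:

- finite smooth $\mathcal O[C_0]$-modules, inflated to $K_r$ for large $r$, with $t_v$ acting trivially;
- the modules $\mathcal V_j\otimes(\psi_\kappa\circ\nu)^{-1}$ and their reductions modulo $p^k$, with $t_v$ acting as $m_{v,j}^{-1}t_v\otimes1$.

In both cases the operators $\mathcal U_v$ act on $H^*(X_r^H,A)$. Put $\mathcal U=\prod_v\mathcal U_v$ and $e=\lim_k\mathcal U^{k!}$. The usual comparison of local systems gives
$$eH^*\big(X_r^H,\mathcal V_j\otimes(\psi_\kappa\circ\nu)^{-1}\big)\otimes\mathbf C=\big(\mathcal H^H(V_j)^{K^p\cap H}\big)^{\kappa\text{-ord}}.\tag{4.1.1}$$

**4.1.2. Lemma.**

1. *Pull-back from $X_r^H$ to $X_{r+1}^H$ is an isomorphism on the image of $e$.*
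2. *For $r\ge k$, the projection $\mathcal V_j\to\mathcal V_j^\circ$ induces an isomorphism*
$$eH^*\big(X_r^H,\mathcal V_j/p^k\otimes(\psi_\kappa\circ\nu)^{-1}\big)\cong eH^*\big(X_r^H,\mathcal V_j^\circ/p^k\otimes(\psi_\kappa\circ\nu)^{-1}\big).$$

*Proof.* (1) We have $t^{-1}\overline N(p^r)t\subset\overline N(p^{r+1})$. By the Iwahori decomposition, the sum defining $\mathcal U$ therefore gives a map from level $r+1$ to level $r$. Its composite with pull-back, in either order, is $\mathcal U$.

(2) The projection is equivariant modulo $p^k$. The rescaled action of $t$ on its kernel is nilpotent, so $\mathcal U$ is nilpotent on the cohomology of the kernel. ∎

For a profinite $\mathcal O[[C_0]]$-module $A$, define
$$\mathbf H^H(A)=\varprojlim_{A'}\,eH^*(X_r^H,A'),$$
where $A'$ runs over the finite discrete quotients of $A$, and $r$ is large in terms of $A'$. All the groups in this limit are finite. A short exact sequence of coefficients therefore gives a long exact sequence. By Lemma 4.1.2, if $A$ is a stable lattice in $V_j^\circ\otimes(\psi_\kappa\circ\nu)^{-1}$, then $\mathbf H^H(A)$ is finitely generated, and $\mathbf H^H(A)\otimes\mathbf C$ is identified with (4.1.1).

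Finally, we define
$$e\circ\operatorname{res}:\mathbf H^G(A)\to\mathbf H^{P_\pm}(A).$$
Both $e$ and $\operatorname{res}$ commute with pull-back in $r$ and with equivariant maps of coefficients. So this map is well defined, natural in $A$, and compatible with the identification with (4.1.1). All of these constructions make sense at any neat tame level, and are compatible with change of tame level and translation by $H(\mathbf A_F^{p,\infty})$.

### 4.2. Restriction to the boundary in the family

Let $\Lambda=\mathcal O[[\Gamma]]$. Let $\mathbf A=\mathcal V_0^\circ\otimes_{\mathcal O}\Lambda$, where $c\in C_0$ acts by $c\otimes[\langle\epsilon(\nu(c))\rangle]^{-1}$, and put $\mathbf H=\mathbf H^G(\mathbf A)$. By (1.4.1) and (3.1.2), the specialisation of $\mathbf A$ at a classical point $\kappa$ is a lattice in $V_j^\circ\otimes(\psi_\kappa\circ\nu)^{-1}$.

**4.2.1. Lemma.** *The $\Lambda$-module $\mathbf H$ is finitely generated. For almost all classical points $\kappa$, specialisation is an isomorphism*
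$$\mathbf H\otimes_{\Lambda,\kappa}\mathbf C\cong\big(\mathcal H^G(V_j)^{K^p}\big)^{\kappa\text{-ord}}.$$

*Proof.* Let $g$ generate the kernel of $\kappa$ on $\Lambda$. The long exact sequence gives
$$0\to\mathbf H/g\mathbf H\to\mathbf H^G(\mathbf A/g\mathbf A)\to\mathbf H[g]\to0 .$$
The middle term is finitely generated over $\mathcal O$, so the compact module $\mathbf H$ is finitely generated by Nakayama's lemma. It then has finitely many associated primes, and $\mathbf H[g][1/p]=0$ for almost all $\kappa$. ∎

Put $E_\pm=W_{\pm,0}\otimes Z$. These spaces are non-zero, by Lemma 2.2.1.

**4.2.2. Proposition.** *There are $\Lambda$-linear maps*
$$\rho_\pm:\mathbf H\to E_\pm\otimes Y_\pm\otimes\Lambda_{\mathbf C}$$
*and isomorphisms $\beta_{\pm,j}:W_{\pm,j}\otimes Z\to E_\pm$ with the following property. For almost all classical points $\kappa$, the specialisation of $\rho_\pm$ at $\kappa$ is the composite of $r_\pm$ with the isomorphism*
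$$(B_\pm^{K^p})^{\kappa\text{-ord}}\to E_\pm\otimes Y_\pm,\qquad w\otimes y\otimes f_\pm^x\mapsto\beta_{\pm,j}(w\otimes x)\otimes y.$$

*Proof.* Write $P=P_\pm$, and consider the character
$$\Psi:P(\mathbf A_F^\infty)\to\Lambda^\times,\qquad\Psi(g)=[\langle\epsilon(\nu(g))\rangle].$$
It is trivial on $P(F)$, on compact subgroups away from $p$, on $N\cap P$ and on each $t_v$. In any finite quotient of $\Lambda$, and for large $r$, its restriction to $K_r\cap P$ factors through $C_0/C(p^r)$. Multiplying sections by $\Psi$ therefore gives an isomorphism
$$\mathbf H^P(\mathcal V_0^\circ)\otimes_{\mathcal O}\Lambda\xrightarrow{\ \sim\ }\mathbf H^P(\mathbf A).\tag{4.2.3}$$
Here we have also used that $\Lambda$ is a product of copies of $\mathcal O$, that $\mathbf H^P$ commutes with products, and that $\mathbf H^P(\mathcal V_0^\circ)$ is finitely generated.

For $z\in\mathbf H$ and $k\in\mathcal K$, we define $\rho_\pm(z)(k)$ in three steps. First form $e(\operatorname{res}(kz))\in\mathbf H^P(\mathbf A)$. Then apply the inverse of (4.2.3). Finally, apply the projection $\operatorname{pr}_\pm$ for the classical point $\kappa=1$. By Lemma 3.2.1, the result lies in $E_\pm\otimes\sigma^{p,\infty}\otimes\Lambda_{\mathbf C}$. Each step is equivariant for $\mathcal K\cap P$, so $\rho_\pm(z)$ belongs to $E_\pm\otimes Y_\pm\otimes\Lambda_{\mathbf C}$.

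To describe its specialisations, specialise (4.2.3) at $\kappa$ and pass to the limit over tame levels. We obtain an isomorphism
$$\mathcal H^P(V_0)^{1\text{-ord}}\otimes(\psi_\kappa\circ\nu)\cong\mathcal H^P(V_j)^{\kappa\text{-ord}}$$
of representations of $P(\mathbf A_F^{p,\infty})$. It respects the summands defined by $\operatorname{pr}_\pm$ and their complements, because these are characterised by unramified components. By Lemma 3.2.1, it induces an isomorphism
$$E_\pm\otimes\sigma_\kappa^{p,\infty}\cong W_{\pm,j}\otimes Z\otimes\sigma_\kappa^{p,\infty}.$$
By Schur's lemma, the inverse has the form $\beta_\kappa\otimes1$.

We claim that $\beta_\kappa$ depends only on $j$. The isomorphism for $x^j\chi$ is the isomorphism for $x^j$, followed by multiplication by the locally constant function $\chi\circ\nu$. This multiplication commutes with the projection $\mathcal V_j\to\mathcal V_j^\circ$, so it is the usual twisting map on $\mathcal H^P(V_j)$. As $\chi$ is trivial at infinity, twisting multiplies automorphic forms by $\chi\circ\nu$. With the conventions of §1.4 this is the identity on $W_{\pm,j}\otimes\sigma^\infty$, and the vectors $v_x$ do not depend on $\kappa$. This proves the claim, and we put $\beta_{\pm,j}=\beta_\kappa$.

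Now let $z\in(\mathcal H^G(V_j)^{K^p})^{\kappa\text{-ord}}$. By Proposition 3.2.2, we can write $r_\pm(z)=\sum w\otimes y\otimes f_\pm^x$. Then
$$\operatorname{pr}_\pm(\operatorname{res}(kz))=\sum w\otimes y(k)\otimes v_x .$$
The projector $e$ for $P$ commutes with $\operatorname{pr}_\pm$ and fixes $v_x$. The required description follows from the naturality of $e\circ\operatorname{res}$. ∎

## 5. Proofs of the main results

### 5.1. Finishing the proof of Theorem 1.2.3

Write $\rho_{\pm,\kappa}$ for the specialisations of $\rho_\pm$. For $s_0+j\ge0$, put
$$\gamma_j=\beta_{-,j}\circ(J_j\otimes1)\circ\beta_{+,j}^{-1}:E_+\to E_-.$$
Passage to the $\kappa$-ordinary part is exact on admissible representations. We may therefore combine Propositions 2.3.1, 3.2.2 and 4.2.2 with Lemma 4.2.1. For almost all classical points $\kappa$, we obtain the following.

**(A)** If $s\ge0$, the image of $(\rho_{+,\kappa},\rho_{-,\kappa})$ is the graph of
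$$\mathcal E(\kappa)\mathcal L(\kappa)\cdot\gamma_j\otimes J_S(\kappa):E_+\otimes Y_+\to E_-\otimes Y_-.$$

**(B)** If $s\le0$, then $\rho_{-,\kappa}$ is surjective.

Since $h\ge1$, there are infinitely many classical points with $s\le0$, so (B) holds for at least one of them. After choosing generators of $\mathbf H$, we can represent $\rho_-$ by a matrix over $\Lambda_{\mathbf C}$. By (B), it has a non-zero minor of size $\dim(E_-\otimes Y_-)$. This minor has only finitely many zeros. Hence $\rho_{-,\kappa}$ is surjective for almost all classical points, including those with $s\ge0$.

As $E_-\otimes Y_-\ne0$, comparison with (A) shows that
$$\gamma_j\ne0\ \text{ for every }j\text{ with }0\le s_0+j\le h-1,\qquad \mathcal L(\kappa)\ne0\ \text{ for almost all }\kappa\text{ with }s\ge0.\tag{5.1.1}$$

Choose $w\in E_+$ and $\lambda\in E_-^*$ such that $\Omega_j:=\lambda(\gamma_jw)$ is non-zero for each of these finitely many $j$. Choose pure tensors $y\in Y_+$ and $\lambda'\in Y_-^*$ such that
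$$\lambda'(J_S(\kappa)y)=\prod_{v\in S}R_v\big(\kappa(\langle q_v\rangle)\big),$$
with each $R_v$ a non-zero rational function. Since $\langle q_v\rangle$ has infinite order in $\Gamma$, this product is the value at $\kappa$ of a non-zero element $R_S\in\operatorname{Frac}\Lambda_{\mathbf C}$.

By (A), the map $\rho_+$ also has a surjective specialisation. So there are $z\in\mathbf H\otimes_\Lambda\Lambda_{\mathbf C}$ and a non-zero $a\in\Lambda_{\mathbf C}$ with $\rho_+(z)=w\otimes y\otimes a$. Put $b=(\lambda\otimes\lambda')(\rho_-(z))\in\Lambda_{\mathbf C}$. Applying (A) once more, we find that
$$b(\kappa)=a(\kappa)\,R_S(\kappa)\,\Omega_j\,\mathcal E(\kappa)\,\mathcal L(\kappa)$$
for almost all classical points with $s\ge0$. Thus $\mathcal R=b/(aR_S)$ has the required interpolation property. It is non-zero by (5.1.1). ∎

### 5.2. Consequences for central values

*Proof of Theorem 1.2.4.* Here $s_0=\frac12\le h-1$, so we may take $j=0$ in Theorem 1.2.3. The non-zero function $\mathcal R$ has only finitely many zeros and poles. This proves the result for the finite order characters of $\Gamma$.

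Every finite order character of $\mathbf Z_p^\times$ is the product of such a character with one of the finitely many powers $\omega^i$. The pairs $(\pi\omega^i,\pi')$ satisfy the same hypotheses as $(\pi,\pi')$, so the result follows in general. ∎

*Proof of Corollary 1.2.5.* Fix a CM type $\Phi$ of $F_0$ and an integer $k$. The character $z\mapsto\prod_{\tau\in\Phi}(\tau z/|\tau z|)^k$ of $(F_0\otimes\mathbf R)^\times$ is trivial on a finite index subgroup of the units. It is therefore the infinite component of a unitary Hecke character of $F_0$. Let $\xi$ be the composite of this Hecke character with the norm from $F$ to $F_0$.

Twisting $\pi$ by $\xi$ adds $k/2$ to $a_{\tau,i}$ if $\tau|_{F_0}\in\Phi$, and subtracts $k/2$ otherwise. Take $k$ large and of the appropriate parity. Then the pair $(\pi\xi,\pi')$ has $h\in\{\frac32,\frac52,\dots\}$. Moreover, at each $\tau$, either every exponent of $\pi\xi$ exceeds every exponent of $\pi'$, or the reverse holds, and the alternative depends only on $\tau|_{F_0}$.

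If $p$ splits completely in $F_0$, then embeddings of $F$ which induce the same $p$-adic place have the same restriction to $F_0$. The pair $(\pi\xi,\pi')$ is therefore ordinary at $p$, by Example 1.2.2(b), and Theorem 1.2.4 applies. ∎
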